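\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\LL{\mathcal{L}}
\def\Z{\mathcal{Z}}
\def\g{\mathfrak{g}}
\def\s{\mathfrak{s}}
\def\1{\mathbf{1}}
\def\ot{\otimes}
\def\Rep{\mathsf{Rep}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\rk{\operatorname{rk}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{A density theorem for the braid group representations of quantum doubles and of unitary braided fusion categories}
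\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the closures of the braid group representations carried by a unitary braided fusion category $\B$, for instance by a quantum double. Suppose that $\B$ is non-degenerate or slightly degenerate, and is generated by a simple object $X$. We call $X$ universal if every unitary endomorphism of every $X^{\ot n}$ is a limit of braids, once a fixed number of auxiliary strands is added. We prove that $X$ is universal if and only if $\B$ is not weakly group-theoretical and no two non-trivial simple summands of $X\ot X^\ast$ centralize each other. This is a density theorem of Freedman--Larsen--Wang type which uses no presentation of the category. It yields a dichotomy for all unitary braided fusion categories: either the category is Morita equivalent to a nilpotent one and its braid group images are finite, or braids approximate all unitary operators on subspaces of exponentially growing dimension.
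\end{abstract}

\section{Introduction}

Drinfeld \cite{Dri86} introduced the quantum double $D(H)$ of a finite-dimensional Hopf algebra $H$ as a source of solutions of the Yang--Baxter equation. Its representations form the center $\Z(\Rep(H))$, so the braid group $B_n$ acts on the $n$-th tensor power of each of them. These actions depend only on the categorical Morita class of $H$. In particular they are shared by the left partial duals of $H$ defined by Li \cite{Li23}. He, Kong and Li \cite{HKL25} proved that the generalized double $K^{\ast\mathrm{cop}}\bowtie_\sigma H$ of Doi and Takeuchi \cite{DT94} is such a partial dual of $K^{\mathrm{op}}\ot H$.

It is then natural to ask how large the groups generated by the braiding are, and how their size reflects the Morita class. The question makes sense for every braided fusion category. In the unitary case it is also the basic mathematical question of topological quantum computation, where one wants to approximate prescribed unitary operators by braids \cite{Row08,RW18}.

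Two kinds of answers are known. Etingof, Rowell and Witherspoon \cite{ERW08} showed in 2008 that twisted doubles of finite groups give finite images. Green and Nikshych \cite{GN21} extended this to all \textit{weakly group-theoretical} categories, that is, those Morita equivalent to a nilpotent fusion category \cite{ENO11}. On the other side, Freedman, Larsen and Wang \cite{FLW02a,FLW02b} proved in 2002 that the unitary Jones representations are projectively dense, with a short list of exceptions. Larsen, Rowell and Wang \cite{LRW05} treated the Birman--Murakami--Wenzl representations, and Kuperberg \cite{Kup11} studied Zariski density of the Jones representations. These density theorems concern specific objects coming from quantum groups, whose braiding has two or three eigenvalues. For general categories, the best results we know are the recent ones of Asher, Berean-Dutcher, Cordova, Parra-Martinez and Tuddenham \cite{ABCPT26} and of Li and Ruan \cite{LR26} on the property F conjecture of \cite{NR11}. They imply that a unitary category of non-integer dimension has an \textit{infinite} braid group image.

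Our purpose is to prove density in general. The representations can be reducible for every $n$ (Remark \ref{rmk:ancilla}), so we allow finitely many auxiliary strands, prepared in a fixed state and returned to it.

\begin{definition}\label{def:universal}
An object $X$ of a unitary braided fusion category is universal if there are $m\geq0$ and an isometry $\iota:\1\to X^{\ot m}$ with the following property. For every $n$ and every unitary $u\in\End(X^{\ot n})$, there are braids $\beta_j\in B_{n+m}$ such that
$$\lim_{j\to\infty}\beta_j\circ(1_{X^{\ot n}}\ot\iota)=u\ot\iota .$$
\end{definition}

Here $m$ and $\iota$ do not depend on $n$ or $u$. We also need the following condition on a simple object $X$, in which $I\cong J$ is allowed:
\begin{equation}\tag{P}\label{P}
c_{J,I}\circ c_{I,J}\neq 1_{I\ot J}\quad\text{for all simple summands } I,J\not\cong\1\text{ of }X\ot X^\ast .
\end{equation}
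It excludes, for example, a product $X_1\boxtimes X_2$ of two non-invertible objects. In terms of the unnormalized $S$-matrix it says that $s_{I,J}\neq d(I)d(J)$. The main result combines Theorems \ref{thm:main} and \ref{thm:dichotomy}.

\begin{theorem}\label{thm:1.1}
Let $\B$ be a unitary braided fusion category with M\"uger center $\mathrm{Vec}$ or $\mathrm{sVec}$, generated by a simple object $X$. The following are equivalent:
\begin{itemize}
\item[\rm(1)] $X$ is universal;
\item[\rm(2)] \eqref{P} holds, and the image of $B_n$ in $\End(X^{\ot n})$ is infinite for some $n$;
\item[\rm(3)] \eqref{P} holds, and $\B$ is not weakly group-theoretical.
\end{itemize}
\end{theorem}

The second half of (3) is automatic when $d(X)^2\notin\mathbb{Z}$. If $X\ot X^\ast$ has only two simple summands, as for the Jones representations, then the second half of (3) implies \eqref{P}. If $\B$ is modular, is not pointed and has no fusion subcategories besides $\mathrm{Vec}$ and $\B$, then every simple object other than $\1$ is universal (Proposition \ref{prop:simple}).

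With no assumption on the M\"uger center or on $X$, we obtain the following dichotomy (=Theorem \ref{thm:dichotomy}). Its form for quantum doubles is Corollary \ref{cor:double}.

\begin{theorem}\label{thm:1.2}
Let $X$ be a non-zero object which generates a unitary braided fusion category $\B$. Then exactly one of the following holds:
\begin{itemize}
\item[\rm(1)] $\B$ is weakly group-theoretical, and $B_n$ has finite image in $\End(X^{\ot n})$ for all $n$;
\item[\rm(2)] There is $\lambda>1$ such that, for all large $n$, some space $\Hom(S,X^{\ot n})$ with $S$ simple has a subspace $W$ of dimension at least $\lambda^n$ on which every unitary operator is a limit of braids.
\end{itemize}
\end{theorem}

The proof has three steps. We first show that universality follows from a single \textit{controlled gate}: a limit of braids which acts non-trivially on some strands only when a separate pair $X\ot X^\ast$ fuses to $\1$. We then construct such gates up to an exponentially small error. These approximate gates force the closure of the image to have almost maximal dimension, and a dimension count finally produces a gate without error.

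Several ingredients adapt known ideas. Commutators serve as AND gates as in Barrington \cite{Bar89}, and braids are simulated by projections as in \cite{BFN08}. A finite symmetry group is removed by a reference frame as in \cite{KMP04}; it arises from the category of tangles in the manner of \cite{TW97,Mug00}. The eigenvalue estimate in Proposition \ref{prop:simple} is L\"uck's \cite{Luc94}.

We should also say what is not proved. We give no bound for $m$, and for the quantum group examples above the cited papers describe the closures more precisely. Unitarity is used throughout. We do not decide whether case (2) of Theorem \ref{thm:1.2} occurs for the double of a Hopf algebra (Question \ref{question}).

Section \ref{sec:2} fixes notation and proves two lemmas on colored braids. Section \ref{sec:3} proves the equivalence of (1) and (2) in Theorem \ref{thm:1.1}. Section \ref{sec:4} relates these conditions to Morita equivalence and treats quantum doubles.

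\section{Preliminaries}\label{sec:2}

We work over $\mathbb{C}$ and use \cite{EGNO15,DGNO10} as general references. The letters $C>0$ and $\rho\in(0,1)$ denote constants which may change from line to line.

\subsection{Unitary braided fusion categories}

Let $\B$ be a unitary fusion category with braiding $c$, which we take to be strict. The braiding is unitary, and there is a ribbon structure with positive dimensions $d(V)$ \cite{Gal14}. Since simple objects have dimension at least $1$,
\begin{equation}\label{eqn:dimHom}
\dim\Hom(V,W)\leq d(V)d(W).
\end{equation}
We write $\tau$ for the normalized trace on $\End(V)$, $\|a\|$ for the operator norm, and $\|a\|_2=\tau(a^\ast a)^{1/2}$. The normalized partial trace $E_W:\End(V\ot W)\to\End(V)$ is a faithful conditional expectation which preserves $\tau$.

Objects $V$ and $W$ \textit{centralize} each other if $c_{W,V}c_{V,W}=1$. An object which centralizes all objects is \textit{transparent}, and such objects form the M\"uger center $\B'$. We call $\B$ \textit{reduced} if $\B'$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. Tensoring with a transparent fermion changes the sign of the twist, so it fixes no simple object. Hence in a reduced category
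\begin{equation}\label{eqn:notransparent}
\1\text{ is the only transparent simple summand of }S\ot S^\ast,\text{ for every simple }S.
\end{equation}

We will use the following known results.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[\rm(1)] (\cite[Proposition 4.1]{ENO11}) Weakly group-theoretical categories are closed under Morita equivalence, fusion subcategories, quotients, Deligne products, centers, group extensions and equivariantizations.
\item[\rm(2)] (\cite[Theorem 1.1]{Nat18}) A weakly group-theoretical braided fusion category without non-trivial Tannakian subcategories is pointed, or is the product of a pointed category and an Ising category.
\item[\rm(3)] (\cite[Theorem 7.2]{GN21}) All braid group images of a weakly group-theoretical braided fusion category are finite.
\item[\rm(4)] (Ocneanu rigidity, \cite{ENO05}, \cite[Section 9.1]{EGNO15}) A braided fusion category is defined over a number field, and has finitely many tensor autoequivalences up to isomorphism.
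\item[\rm(5)] (Vafa's theorem, \cite{Eti02}) In a braided fusion category every $c_{W,V}c_{V,W}$ has finite order.
\end{itemize}
\end{lemma}

\subsection{Colored braids and their Lie algebras}

A braid whose strands are colored by objects $V_1,\dots,V_n$ gives a unitary morphism from $V_1\ot\cdots\ot V_n$ to the permuted product. Let $G(V_1,\dots,V_n)$ be the closure of the image of the pure braid group. Let $G_i(V_1,\dots,V_n)$ be the closure of the image of those pure braids which become trivial when the $i$-th strand is erased. We denote the complexified Lie algebras by $\g$ and $\g_i$. They are $\ast$-closed Lie subalgebras of $\End(V_1\ot\cdots\ot V_n)$, hence reductive, and their skew-adjoint parts are the real Lie algebras. The following properties will be used without comment.
\begin{itemize}
\item Conjugation by a colored braid carries $G$ and $G_i$ to the corresponding groups of the permuted sequence. Adding a strand embeds them into the groups of the longer sequence. Cabling gives $G(V_1\ot V_2,V_3,\dots)\subset G(V_1,V_2,V_3,\dots)$.
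\item The group $G$ commutes with $\End(V_1)\ot\cdots\ot\End(V_n)$. On a product of summands of the $V_i$, a braid acts as the same braid colored by these summands. If the $i$-th summand is $\1$, then $G_i$ acts trivially.
\item The subgroup $G_i$ is normal in $G$. Hence $gxg^{-1}-x\in\g_i$ for $g\in G_i$ and $x\in\g$.
\end{itemize}

\begin{notation}\label{not:words}
Fix a non-invertible simple object $X$, and put $d=d(X)$ and $t=d^{-2}<1$. A word is a tensor product of the letters $X$ and $X^\ast$, which are treated as distinct colors. For a word $w$, the notation $G(w)$ refers to one strand per letter. We put $Z=X\ot X^\ast$ and $Z^m=Z^{\ot m}$. In a list such as $G(Z,Z,w)$, each displayed $Z$ is a single strand.

Let $e\in\End(Z)$ be the projection onto $\1$. An arc projection in $\End(w)$ is a projection $\beta^{-1}(e\ot1)\beta$, where $\beta:w\to Z\ot w'$ is a colored braid between words.
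\end{notation}

On $T=X\ot X^\ast\ot X$, the projections $e_1,e_2$ onto $\1$ in the first two and in the last two letters are arc projections. They satisfy
\begin{equation}\label{eqn:TL}
e_1e_2e_1=te_1,\qquad e_2e_1e_2=te_2,\qquad\tau(e_1)=\tau(e_2)=t .
\end{equation}
Since $\1\subset Z$, some power of $Z$ contains every simple object of the fusion subcategory generated by $Z$. We fix such a power and call it $R$. Recall also that every simple object of the fusion subcategory generated by a non-zero object occurs in a positive tensor power of that object.

\subsection{Overcrossings, undercrossings and common kernels}

By rigidity, $a\in\End(L\ot S)$ corresponds to a morphism $L^\ast\ot L\to S\ot S^\ast$. Denote its image by $I(a)$. For an object $Y$ put $c^+_{S,Y}=c_{S,Y}$ and $c^-_{S,Y}=c_{Y,S}^{-1}$, and define
$$a_Y^\pm=(1_L\ot c^\pm_{S,Y})(a\ot1_Y)(1_L\ot c^\pm_{S,Y})^{-1}\in\End(L\ot Y\ot S).$$

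\begin{lemma}\label{lem:cross}
\begin{itemize}
\item[\rm(1)] If $S$ is simple and $a\notin\End(L)\ot1_S$, then $I(a)$ has a simple summand different from $\1$.
\item[\rm(2)] For $\lambda\in\mathbb{C}$, we have $a^+_Y=\lambda a^-_Y$ if and only if $c_{Y,I(a)}c_{I(a),Y}=\lambda$.
\item[\rm(3)] $E_S(a_Y^\pm)=E_S(a)\ot1_Y$.
\end{itemize}
\end{lemma}

\begin{proof}
If $I(a)$ lies in the summand $\1$ of $S\ot S^\ast$, then the mate of $a$ factors through the coevaluation, so $a\in\End(L)\ot1_S$. This gives (1).

Put $I=I(a)$ and write $a=(1\ot\mu)(\nu\ot1)$ with $\nu:L\to L\ot I$ and $\mu:I\ot S\to S$. Here the mate $L^\ast\ot L\to I$ of $\nu$ is epic, and the mate $I\to S\ot S^\ast$ of $\mu$ is monic. Naturality of the braiding gives
$$a^\pm_Y=(1_{L\ot Y}\ot\mu)(1_L\ot c^\pm_{I,Y}\ot1_S)(\nu\ot1_{Y\ot S}).$$
The mate of the right side is $c^\pm_{I,Y}$, preceded by an epimorphism and followed by a monomorphism. This proves (2). Taking the partial trace replaces $\mu$ by a morphism $I\to\1$, which slides through $c^\pm_{I,Y}$. This proves (3).
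\end{proof}

\begin{corollary}\label{cor:cross}
Let $S_1,\dots,S_n$ be simple, let $a\in\End(S_1\ot\cdots\ot S_n)$ be non-scalar, and let $Y$ be an object. There are an index $j$, a simple summand $I\not\cong\1$ of $S_j\ot S_j^\ast$, and a pure braid $\beta$ on $S_1\ot\cdots\ot S_n\ot Y$ which becomes trivial when $Y$ is erased, such that
$$\beta(a\ot1)\beta^{-1}=\lambda(a\ot1)\quad\text{implies}\quad c_{Y,I}c_{I,Y}=\lambda .$$
\end{corollary}

\begin{proof}
Take $j$ minimal such that $a=a'\ot1$ with $a'\in\End(S_1\ot\cdots\ot S_j)$. Let $\beta$ bring $Y$ next to $S_j$, apply $c_{Y,S_j}c_{S_j,Y}$, and bring $Y$ back along the same path. The displayed equation then says that $(a')^+_Y=\lambda(a')^-_Y$, and Lemma \ref{lem:cross} applies.
\end{proof}

The next lemma says that the conjugates of a non-zero operator have almost no common kernel.

\begin{lemma}\label{lem:kernel}
Suppose that $\B$ is reduced and generated by $X$. Let $y=Y_1\ot\cdots\ot Y_k$ with all $Y_i$ simple. Let $\mathcal{S}(w)\subset\End(y\ot w)$ be subsets, indexed by words, which are stable under adding letters on the right and under conjugation by colored braids whose permutation fixes $1,\dots,k$. Let $\pi_w$ be the projection onto the common kernel of $\mathcal{S}(w)$. If some $\mathcal{S}(w)$ contains a non-zero element, then
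$$\tau(\pi_w)\leq C\rho^m\quad\text{whenever each letter occurs at least $m$ times in }w .$$
\end{lemma}

\begin{proof}
The projections $\pi_w$ are compatible with the conjugations in the statement, and $\pi_{w\ot w'}\leq\pi_w\ot1$. So the support of $E_w(1-\pi_w)\in\End(y)$ depends only on the number of letters of each kind, and increases with these numbers. It reaches a maximum $s\neq0$ at some $w_0=Z^{m_0}$. By faithfulness of $E_w$ we have $1-\pi_w\leq s\ot1$ for all $w$.

Put $b=E_{w_0}(1-\pi_{w_0})$. For a word $L$ put $\pi'_L=(\pi_{w_0})^+_L\in\End(y\ot L\ot w_0)$. By Lemma \ref{lem:cross}(3),
\begin{equation}\label{eqn:fresh}
\pi_{L\ot w_0}\leq\pi'_L,\qquad E_{w_0}(1-\pi'_L)=b\ot1_L .
\end{equation}

Let $\beta$ be a pure braid on $y\ot X$. Since $\beta\ot1$ commutes with $\pi_{X\ot w_0}$, we have
$$(\beta\ot1)(1-\pi'_X)(\beta\ot1)^{-1}\leq1-\pi_{X\ot w_0}\leq s\ot1 .$$
Applying $E_{w_0}$ and taking supports gives $\beta(s\ot1)\beta^{-1}\leq s\ot1$. The traces agree, so equality holds. An object which centralizes $X$ is transparent. Therefore $s$ is scalar by Corollary \ref{cor:cross} and \eqref{eqn:notransparent}. Thus $s=1$, and $b\geq\varepsilon$ for some $\varepsilon>0$.

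For every word $L$, \eqref{eqn:fresh} now gives
\begin{align*}
\varepsilon\,\tau(\pi_L)\leq\tau\big((\pi_L\ot1)(1-\pi'_L)\big)
&=\tau\big((\pi_L\ot1-\pi_{L\ot w_0})(1-\pi'_L)\big)\\
&\leq\tau(\pi_L)-\tau(\pi_{L\ot w_0}).
\end{align*}
So $\tau(\pi_{L\ot w_0})\leq(1-\varepsilon)\tau(\pi_L)$, and the lemma follows by iteration.
\end{proof}

\section{Realization of unitary operators by braids}\label{sec:3}

In this section $\B$ is reduced and is generated by the non-invertible simple object $X$. A family of subspaces of the algebras $\End(w)$, indexed by words, is called \textit{stable} if it is preserved by adjoints, by adding letters and by conjugation with colored braids.

Let $\kappa:A\to w'$ be an isometry with $A\neq0$. We say that $x\in\End(w\ot w')$ \textit{induces} $a\in\End(w)$ \textit{along} $\kappa$ if
$$x(1\ot\kappa)=a\ot\kappa\quad\text{and}\quad x^\ast(1\ot\kappa)=a^\ast\ot\kappa .$$
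This relation respects linear combinations, products, adjoints and exponentials. It is also transitive: if $x$ induces $b$ along $\kappa$, and $b$ induces $a$ along $\kappa'$, then $x$ induces $a$ along $\kappa'\ot\kappa$.

\subsection{The algebra generated by arc projections}

Let $\N(w)$ be the unital algebra generated by the arc projections in $\End(w)$. Let $\T$ be the category of tangles. Its objects are the words, and $\T(w,w')\subset\Hom(w,w')$ is spanned by the morphisms obtained from braidings, evaluations, coevaluations and their adjoints by composition and tensor product. Note that $\g(w)\subset\T(w,w)$.

\begin{lemma}\label{lem:tangles}
If $a\in\T(w,w)$, then $a\ot e^{\ot j}\in\N(w\ot Z^j)$ for all large $j$.
\end{lemma}

\begin{proof}
The elements $a\in\End(w)$ with this property form a stable family of algebras $\D(w)$ which contains the arc projections. By definition, $a\ot e\in\D$ implies $a\in\D$. Hence $\D$ is closed under compression by the isometry $\1\to Z$. It is then closed under the partial trace over the last letter, because $(1\ot e)(a\ot1_{X^\ast})(1\ot e)=E_X(a)\ot e$, and similarly for the letter $X^\ast$.

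Write $\sigma_i$ for the braiding of the letters in positions $i$ and $i+1$. On $X\ot X\ot X^\ast$ let $p=1\ot e$. Then
$$(\sigma_1p\sigma_1^{-1})\,p=\zeta\,\sigma_1p,$$
where $\zeta=E_X(c_{X,X}^{-1})$ is a scalar of modulus $1/d$. The partial trace of $\sigma_1p$ is $t\,c_{X,X}$, so $c_{X,X}\in\D$. In the same way $c_{X^\ast,X^\ast}\in\D$.

On $T=X\ot X^\ast\ot X$, naturality gives $e_2\sigma_1\sigma_2^2\sigma_1=e_2$. Thus
$$e_2\sigma_1^{-2}=e_2\,(\sigma_1\sigma_2^2\sigma_1^{-1})\in\D,$$
since here $\sigma_2^2$ acts on two letters $X$. A partial trace shows that $c_{X^\ast,X}c_{X,X^\ast}\in\D$.

The conjugates of these three operators generate all colored braids $w\to w$. Finally, by naturality, the cups of a tangle can be moved to the bottom right and its caps to the top right. So $\T(w,w)$ is spanned by compressions of colored braids $w\ot Z^j\to w\ot Z^j$.
\end{proof}

Tangles need not span $\End(w)$, since $\B$ may have symmetries which fix $X$. A fixed auxiliary state removes this obstruction, and also makes the number $j$ uniform.

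\begin{proposition}\label{prop:frame}
There are a word $w_1$ and an isometry $\iota_1:\1\to w_1$ such that, for every word $w$, each element of $\End(w)$ is induced along $\iota_1$ by an element of $\N(w\ot w_1)$.
\end{proposition}

\begin{proof}
\textit{Step 1: tangles are the invariants of a group.} The tangle $E_X(c_{X,w}c_{w,X})$ acts on a simple summand $S$ of $w$ by the scalar $\tau(c_{X,S}c_{S,X})$. This scalar equals $1$ exactly when $S$ is transparent. The twist of $w$ is also a tangle, and it is $-1$ on a transparent fermion. Hence the projection onto the $\1$-isotypic part $w^0$ of $w$ belongs to $\T(w,w)$.

Complete $\T$ under direct sums and subobjects. Consider the objects whose image in $\B$ is a multiple of $\1$. They form a symmetric rigid $C^\ast$-tensor category, on which $\Hom_\B(\1,-)$ is a symmetric unitary fiber functor. By Tannaka--Krein duality it is the representation category of a compact group $\Gamma$. Thus $\Gamma$ acts unitarily on $\Hom(\1,w)=\Hom(\1,w^0)$, with invariants $\T(\1,w)$. The action commutes with tangles. It also respects tensor products of vectors, since the inclusion $w^0\ot w'^0\to(w\ot w')^0$ is a morphism in the completion of $\T$.

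Transport this action to $\Hom(w,w')\cong\Hom(\1,w'\ot w^\ast)$. It preserves composition and tensor products, and its invariants are $\T(w,w')$. It preserves traces and inner products, so it preserves adjoints.

\textit{Step 2: a reference frame.} Since $X$ generates $\B$, each $\gamma\in\Gamma$ extends to a tensor autoequivalence of $\B$. By Lemma \ref{lem:known}(4), the elements for which it is isomorphic to the identity form a subgroup of finite index. Such a monoidal isomorphism is scalar on each letter, hence on each word. So this subgroup acts trivially on every $\End(w)$.

Therefore $\Gamma$ acts on the algebras $\End(w)$ through a finite quotient $\overline\Gamma$, which is faithful on $\End(v)\cong\Hom(\1,v\ot v^\ast)$ for some word $v$. This representation contains the trivial one, so one of its tensor powers contains the regular representation. We obtain a word $w_2$ and an isometry $\xi:\1\to w_2$ such that the projections $\gamma(\xi\xi^\ast)$, $\gamma\in\overline\Gamma$, are mutually orthogonal. For an endomorphism $b$ of any word, put
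$$\Theta(b)=\sum_{\gamma\in\overline\Gamma}\gamma(b)\ot\gamma(\xi\xi^\ast)\ot e^{\ot j}.$$
The map $\Theta$ is a $\ast$-homomorphism. It commutes with adding letters on the left and with conjugating $b$ by colored braids. Moreover $\Theta(b)$ induces $b$ along the isometry $\xi':\1\to w_2\ot Z^j$ formed by $\xi$ and $j$ normalized coevaluations. The sum over $\overline\Gamma$ is invariant, so it lies in $\T$. By Lemma \ref{lem:tangles} we can fix $j$ so large that $\Theta$ maps the two finite-dimensional algebras $\End(X\ot R)$ and $\End(X^\ast\ot R)$ into $\N$.

\textit{Step 3: uniformity in $w$.} Let $\mathcal{M}(w)$ be the algebra of all $b\in\End(w\ot R)$ with $\Theta(b)\in\N$, and let $\iota_0:\1\to R$ be an isometry. We claim that for a non-empty word $w$, every morphism $\nu:w\to w\ot R$ has the form $b(1\ot\iota_0)$ with $b\in\mathcal{M}(w)$.

This is clear for one letter. Let $w=L\ot S$, where $S$ is a letter. Every simple summand of $L^\ast\ot L$ occurs in $R$. Factoring the mate $L^\ast\ot L\to S\ot R\ot S^\ast$ of $\nu$, we write $\nu$ as a sum of morphisms
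$$(1_L\ot\mu)(\nu'\ot1_S),\qquad\nu':L\to L\ot R,\quad\mu:R\ot S\to S\ot R .$$
By induction $\nu'=b'(1\ot\iota_0)$ with $b'\in\mathcal{M}(L)$. The displayed morphism is then
$$(1_L\ot\mu c_{R,S}^{-1})\circ(b')^+_S\circ(1_w\ot\iota_0),$$
and its first two factors lie in $\mathcal{M}(w)$. This proves the claim.

Apply it to $\nu=a\ot\iota_0$. Since $1\ot\iota_0\iota_0^\ast\in\mathcal{M}(w)$, we get $a\ot\iota_0\iota_0^\ast\in\mathcal{M}(w)$. So $\Theta(a\ot\iota_0\iota_0^\ast)$ lies in $\N$ and induces $a$ along $\iota_1=\iota_0\ot\xi'$.
\end{proof}

\subsection{One controlled gate suffices}

The next proposition will be applied twice, first to a family which approximates $\g$ and then to $\g$ itself.

\begin{proposition}\label{prop:control}
Let $\LL(w)\subset\End(w)$ be a stable family of Lie algebras. Suppose there are a word $w_0$ and a non-zero $\ast$-closed semisimple Lie algebra $\s\subset\End(w_0)$ such that
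$$e\ot\s\subset\LL(Z\ot w_0).$$
Then there are a word $w_\ast$ and an isometry $\iota:\1\to w_\ast$ such that, for every word $w$, each element of $\End(w)$ is induced along $\iota$ by an element of $\LL(w\ot w_\ast)$.
\end{proposition}

\begin{proof}
We have $[e\ot1\ot h,\,1\ot e\ot h']=e\ot e\ot[h,h']$ and $\s=[\s,\s]$. Hence $e\ot e\ot\s\subset\LL$. Choose a self-adjoint $h\in\s$ with eigenvalue $1$, and let $\kappa$ be an isometry onto the corresponding eigenobject of $w_0$.

Let $\mathcal{R}\subset\End(w\ot T)$ be the Lie algebra of elements induced along $\kappa$ by $\LL(w\ot T\ot w_0)$. By stability it contains $1\ot e_1$, $1\ot e_2$, and $p\ot e_1$ for every arc projection $p\in\End(w)$. By \eqref{eqn:TL} there are $2\times2$ matrix units $f_{ij}\in\End(T)$ such that $f_{11}=e_1$ and $f_{12}$ is proportional to
$$e_1e_2(1-e_1)=\tfrac12\big([e_1,[e_1,e_2]]+[e_1,e_2]\big).$$
So $1\ot f_{12}$ and its adjoint $1\ot f_{21}$ lie in $\mathcal{R}$. Now
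$$[p\ot f_{11},\,b\ot f_{12}]=pb\ot f_{12},\qquad[b\ot f_{12},\,1\ot f_{21}]=b\ot(f_{11}-f_{22}).$$
It follows that $b\ot(f_{11}-f_{22})\in\mathcal{R}$ for all $b\in\N(w)$. This element induces $b$ along an isometry onto the image of $e_1$.

Combine this with Proposition \ref{prop:frame}. By transitivity we obtain the conclusion for an isometry $A\to w'$ with $A\neq0$, which does not depend on $w$. Finally put $w_\ast=w'\ot w'^\ast$, and take any isometry $\iota$ from $\1$ to the subobject $A\ot w'^\ast$.
\end{proof}

\subsection{Approximate controlled gates}

In this subsection we assume that \eqref{P} holds and that some $G(w)$ is infinite. By Lemma \ref{lem:known}(5), the pure braid group is generated by finitely many elements which act with finite order. So its determinant on each space $\Hom(S,w)$ takes finitely many values. Therefore $\g(w)$ is traceless, and it contains a non-scalar element.

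\begin{lemma}\label{lem:support}
Let $w$ be a word in which each letter occurs at least $m$ times. The algebra spanned by $G_1(Z,Z,w)$ contains a projection $p\leq(1-e)\ot(1-e)\ot1_w$ such that
$$\tau\big((1-e)\ot(1-e)\ot1_w-p\big)\leq C\rho^m .$$
\end{lemma}

\begin{proof}
Let $p$ be the unit of the $\ast$-algebra generated by $\g_1(Z,Z,w)\cap\g_2(Z,Z,w)$, so that $1-p$ projects onto the common kernel. Decompose both copies of $Z$ into simple objects. On a summand $Y\ot Y'\ot w$ we have $p=0$ if $Y$ or $Y'$ is $\1$. Suppose that neither is $\1$. By Lemma \ref{lem:kernel}, it suffices to find, for one word $w$, an element of $\g_1\cap\g_2$ which is non-zero on $Y\ot Y'\ot w$.

Take a non-scalar element $h$ of some $\g(w)$. After conjugating by a colored braid, we may assume that $w=L\ot S$ for a letter $S$ and that $h\notin\End(L)\ot1$. Write $D_Ya=a^+_Y-a^-_Y$, always with respect to the last letter $S$.

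The operators $a_Z^+$ and $a_Z^-$ are conjugate by the double braiding of the new strand $Z$ with $S$. Hence $D_Z$ maps $\g$ into the Lie algebra $\g_i$ belonging to the new strand. It also preserves membership in the Lie algebras $\g_i$ belonging to the old strands. So $D_ZD_Zh$ lies in the Lie algebras belonging to both new strands.

Its restriction to $L\ot Y\ot Y'\ot S$ is $D_{Y'}D_Yh$. By Lemma \ref{lem:cross}(1),(2) and \eqref{P}, we have $D_Yh\neq0$. By Lemma \ref{lem:cross}(3), $E_S(D_Yh)=0$, so $D_Yh\notin\End(L\ot Y)\ot1$. The same argument gives $D_{Y'}D_Yh\neq0$. Moving the two new strands to the left completes the proof.
\end{proof}

\begin{corollary}\label{cor:nonabelian}
Some $\g(w)$ is non-abelian.
\end{corollary}

\begin{proof}
The projection $p$ lies in the algebra generated by $\g$. By stability, the algebra generated by $\g(Z\ot T\ot Z^m)$ contains projections which approach $(1-e)\ot(1-e_i)\ot1$ in $\|\cdot\|_2$, for $i=1,2$. Since $[e_1,e_2]\neq0$, they do not commute when $m$ is large.
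\end{proof}

For a word $v$, put $\Pi(v)=G_1(Z,v)$ and $q=(1-e)\ot1_v$. Define
$$\C(v)=\{x\in\End(Z\ot v)\mid x=qxq,\ \ x\text{ commutes with }\Pi(v)\}.$$

\begin{lemma}\label{lem:commutant}
\begin{itemize}
\item[\rm(1)] Fix $a\in\T(w,w)$. Then $\big\|[x,1_Z\ot a\ot1]\big\|_2\leq C\rho^m\|x\|$ for all $m$ and all $x\in\C(w\ot Z^m)$.
\item[\rm(2)] $\dim\C(Z^n)\leq C\rho^nd^{4n}$ for all $n$.
\end{itemize}
\end{lemma}

\begin{proof}
We regard $\End(v)$ as a subalgebra of $\End(Z\ot v)$. Let $f\in\End(v)$ be an arc projection, and suppose that each letter occurs at least $m$ times in $v$. Conjugating Lemma \ref{lem:support} by a colored braid on $v$, we can write
\begin{equation}\label{eqn:defect}
q(1-f)=p_f+\delta_f,\qquad\tau(\delta_f)\leq C\rho^m .
\end{equation}
Here $p_f$ and $\delta_f$ are projections, $p_f$ commutes with $\C(v)$, and the constants do not depend on $f$.

(1) Let $\|x\|\leq1$. By \eqref{eqn:defect}, $\|[x,f]\|_2=\|[x,\delta_f]\|_2\leq C\rho^m$. Choose $j\geq1$ as in Lemma \ref{lem:tangles}. Split off $l=\lfloor m/j\rfloor$ blocks $Z^j$ from $Z^m$, and let $P_i$ be the projection $e^{\ot j}$ on the $i$-th block. Each $aP_i$ is a braid conjugate of $aP_1$, which is a fixed polynomial in arc projections, and likewise for $P_i$. By the Leibniz rule,
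$$[x,a]P_i=[x,aP_i]-a[x,P_i]$$
has norm $\|\cdot\|_2$ at most $C\rho^m$. Now use $1=\sum_iP_i\prod_{i'<i}(1-P_{i'})+\prod_i(1-P_i)$. We get
$$\|[x,a]\|_2\leq lC\rho^m+2\|a\|(1-t^j)^{l/2},$$
which is exponentially small in $m$.

(2) Let $f_i$ be the projection $e$ on the $i$-th factor of $Z^n$, and let $\delta$ be the supremum of the $\delta_{f_i}$. Then $\tau(\delta)\leq nC\rho^n$. By \eqref{eqn:dimHom}, the conditions $x\delta=\delta x=0$ define a subspace of $\C(Z^n)$ of codimension at most $2\tau(\delta)d^{4n+4}$. By \eqref{eqn:defect}, its elements commute with all $f_i$. Apply \eqref{eqn:dimHom} to the $2^n$ joint eigenobjects of the $f_i$. This shows that their commutant has dimension at most $(t^2+(1-t)^2)^nd^{4n+4}$.
\end{proof}

For $h\in\g(v)$, average $1\ot h$ with respect to the Haar measure of $\Pi(v)$. This group acts trivially on the image of $e\ot1$, so
\begin{equation}\label{eqn:average}
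\int_{\Pi(v)}g(1\ot h)g^{-1}\,dg=e\ot h+r(h)\ \in\ \g(Z\ot v),
\end{equation}
where $r(h)\in\C(v)$ and $\|r(h)\|\leq\|h\|$. The linear map $r$ preserves adjoints. It is equivariant for $G(v)$, because $1\ot G(v)$ normalizes $\Pi(v)$. Differentiating gives
\begin{equation}\label{eqn:equivariant}
r([h',h])=[1\ot h',\,r(h)]\qquad(h,h'\in\g(v)).
\end{equation}

\begin{proposition}\label{prop:growth}
$\limsup_{n\to\infty}\,(\dim\g(Z^n))^{1/n}=d^4$.
\end{proposition}

\begin{proof}
The upper bound follows from \eqref{eqn:dimHom}. For the lower bound, let $\LL(w)$ consist of those $a\in\End(w)$ for which there are $a_m\in\g(w\ot Z^m)$, bounded in operator norm, with $\|a\ot1-a_m\|_2$ exponentially small in $m$. This is a stable family of Lie algebras.

By Corollary \ref{cor:nonabelian}, some $\s=[\g(w_0),\g(w_0)]$ is non-zero. Apply \eqref{eqn:average} to $v=w_0\ot Z^m$. By \eqref{eqn:equivariant} and Lemma \ref{lem:commutant}(1), $\|r(h\ot1)\|_2$ is exponentially small for each $h\in\s$. Hence $e\ot\s\subset\LL$. Let $\iota:\1\to w_\ast$ be given by Proposition \ref{prop:control}.

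Choose orthonormal vectors $\eta_1,\eta_2$ in $\Hom(\1,Z^2)\cong\End(Z)$, and fix $k$. For skew-adjoint $a\in\End(Z^k)$, choose a skew-adjoint $x(a)\in\LL(Z^k\ot Z^2\ot w_\ast)$ which induces $a\ot\eta_1\eta_1^\ast$ along $\iota$. Choose skew-adjoint approximants $x(a)_m$ as well, making all choices real-linear in $a$. Let $y\in\LL(Z^2\ot w_\ast)$ induce $\eta_1\eta_2^\ast$.

Consider the word $v=(Z^k)^{\ot l}\ot Z^2\ot w_\ast$ and a unitary $u=u_1\ot\cdots\ot u_l$. Write $u_i=\exp(a_i)$ with $a_i$ skew-adjoint and $\|a_i\|\leq\pi$. Conjugating $1\ot x(a_i)$ by a braid which permutes the blocks $Z^k$, we get an element $x_i$ which induces $a_i$ on the $i$-th block, tensored with $\eta_1\eta_1^\ast$. Put $g=\prod_i\exp(x_i)$. Then
$$g(1\ot y)g^{-1}\quad\text{induces}\quad u\ot\eta_1\eta_2^\ast .$$

Replace all $x_i$ and $y$ by their approximants. We have $\|\exp x-\exp x'\|_2\leq\|x-x'\|_2$ for skew-adjoint $x,x'$. So we obtain an element of $\g(v\ot Z^m)$ at distance at most $Cl\rho^m$ from $g(1\ot y)g^{-1}\ot1$. The constants depend on $k$, but not on $l$, $m$ or $u$. The linear map
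$$\Psi:\End(v\ot Z^m)\to\End(Z^{kl}),\qquad b\mapsto(1\ot\eta_1\ot\iota)^\ast\,E_{Z^m}(b)\,(1\ot\eta_2\ot\iota)$$
is bounded for $\|\cdot\|_2$, uniformly in $l$ and $m$. Take $m=\lceil\sqrt{l}\,\rceil$ with $l$ large. Then every product unitary $u$ lies within distance $1/2$ of the subspace $U=\Psi(\g(v\ot Z^m))$.

Let $n_S$ be the multiplicity of a simple summand $S$ in $Z^k$. For large $k$, write $Z^k=Z^{k'}\ot R$. Some simple object $S'$ has multiplicity at least $d^{2k'}/C$ in $Z^{k'}$, and $S\subset S'\ot R$. So $n_S\geq d^{2k}/C$ with a constant independent of $k$. For a Haar random unitary $u_1\in\End(Z^k)$, Schur orthogonality gives
$$\mathbb{E}\,|\tau(b^\ast u_1)|^2\leq\mu\|b\|_2^2,\qquad\mu=\max_S\frac{d(S)}{d^{2k}n_S}\leq C_0d^{-4k},$$
where $C_0$ does not depend on $k$. For independent $u_1,\dots,u_l$, the covariance operator of $u$ is a tensor power, so it has norm at most $\mu^l$. Thus the expected squared norm of the projection of $u$ to $U$ is at most $\mu^l\dim U$. It is also at least $3/4$. Hence
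$$\dim\g(v\ot Z^m)\geq\dim U\geq\tfrac34\,(d^{4k}/C_0)^l .$$
After adding letters and permuting, $v\ot Z^m$ becomes $Z^n$ with $n=kl+O(\sqrt l)$. So the upper limit is at least $C_0^{-1/k}d^4$, and we let $k\to\infty$.
\end{proof}

\subsection{An exact controlled gate and the density theorem}

\begin{theorem}\label{thm:main}
Let $\B$ be reduced and generated by a simple object $X$. Then $X$ is universal if and only if \eqref{P} holds and the image of some $B_n$ in $\End(X^{\ot n})$ is infinite.
\end{theorem}

\begin{proof}
If $X$ is invertible, all images are finite and both conditions fail. So assume that it is not.

Suppose that \eqref{P} holds and that some image is infinite. By Proposition \ref{prop:growth} and Lemma \ref{lem:commutant}(2), there is $n$ for which the kernel of
$$r:\g(Z^n)\to\C(Z^n)$$
has dimension greater than $d^{2n}$. By \eqref{eqn:equivariant}, this kernel is a $\ast$-closed ideal. It is not abelian, because a commutative $\ast$-subalgebra of $\End(Z^n)$ has dimension at most $d(Z^n)=d^{2n}$. So its derived algebra $\s$ is semisimple and non-zero. By \eqref{eqn:average},
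$$e\ot\s\subset\g(Z\ot Z^n).$$

Proposition \ref{prop:control} therefore applies to $\LL=\g$. Every skew-adjoint endomorphism of a word $w$ is induced along $\iota$ by an element of $\g(w\ot w_\ast)$, hence also by the skew-adjoint part of that element. Exponentiating, we see that every unitary in $\End(w)$ is induced by an element of $G(w\ot w_\ast)$. Finally, embed $X^\ast$ isometrically in a tensor power of $X$, and cable the strands of $w_\ast$ colored by $X^\ast$ accordingly. This shows that $X$ is universal.

Conversely, let $X$ be universal. The limits of braids which induce a unitary along $\iota$ form a compact group, which maps onto the connected unitary group of $\End(X^{\ot n})$. Its identity component does so as well. Thus the images are infinite, and every unitary is induced by a limit of pure braids.

Suppose that non-trivial simple summands $I,J$ of $Z$ centralize each other. Choose $a,b\in\End(X\ot X)$ with $I(a)\cong I$ and $I(b)\cong J$. They are non-scalar. Let $a$ act on the strands $1,2$ and let $b$ act on the strands $3,4$. For a pure braid $\beta$, the operator $\beta a\beta^{-1}$ is represented by vertical strands together with a horizontal ribbon colored by $I$, which joins the strands $1$ and $2$ along some arc. Similarly, $b$ is represented by a horizontal ribbon colored by $J$ between the strands $3$ and $4$. Exchanging the heights of the two ribbons only changes crossings between $I$ and $J$. Hence $[\beta a\beta^{-1},b]=0$. By universality, $[uau^{-1},b]=0$ for all $n\geq4$ and all unitaries $u\in\End(X^{\ot n})$.

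Choose $n$ with $R\subset X^{\ot(n-4)}$, and a simple $S\subset X^{\ot4}$. Every simple $S'\subset X^{\ot4}$ satisfies $S\subset S'\ot R$. So $\End(X^{\ot4})$ acts faithfully on $\Hom(S,X^{\ot n})$, and $a,b$ act there as non-scalar matrices. But the unitary conjugates of a non-scalar matrix generate the full matrix algebra. This is a contradiction.
\end{proof}

\begin{remark}\label{rmk:ancilla}
The auxiliary strands are needed, and not only to correct determinants. Suppose that $X$ is a summand of a connected commutative separable algebra $A\in\B$. Then the multiplication $X^{\ot n}\to A$ is invariant under $B_n$, and gives invariant vectors in the spaces $\Hom(S,X^{\ot n})$. Symmetries of $\B$ which fix $X$ give further invariant subspaces. Nevertheless, if $X$ is universal, the closure of the image of $B_{n+m}$ has dimension at least $\dim\End(X^{\ot n})$. This is the largest possible value up to a constant factor.
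\end{remark}

\section{Further consequences for Morita equivalence and quantum doubles}\label{sec:4}

\subsection{Almost simple categories}

Call $\B$ \textit{almost simple} if it is reduced, is not pointed, and all its proper fusion subcategories lie in $\B'$.

\begin{lemma}\label{lem:reduction}
Suppose that $\B$ is not weakly group-theoretical. Then there is an almost simple unitary category $\B_1$ with the following property. For each simple $X_1\in\B_1$ there is a simple $Y\in\B$ such that every $B_n$-module $\Hom(S_1,X_1^{\ot n})$ embeds in a direct sum of modules $\Hom(S,Y^{\ot n})$.
\end{lemma}

\begin{proof}
We use two operations: passing to a fusion subcategory, and de-equivariantizing by a transparent Tannakian subcategory. Both preserve unitarity \cite{Mug00}, and both have the stated property. For the second one, let $F$ be the canonical dominant braided functor and choose $Y$ with $X_1\subset F(Y)$. Then
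$$\Hom(S_1,X_1^{\ot n})\subset\bigoplus_S\Hom(S_1,F(S))\ot\Hom(S,Y^{\ot n}).$$

Apply these operations for as long as the result is smaller and is not weakly group-theoretical. The global dimension drops by at least $1$ each time, so we reach a final category $\B_1$. Its proper fusion subcategories are weakly group-theoretical. By Lemma \ref{lem:known}(1), it has no non-trivial grading. The double braiding with an invertible object defines a grading, so all invertible objects of $\B_1$ are transparent.

Suppose that $\Rep(G)\subset\B_1$ is Tannakian and $G\neq1$. Its centralizer, de-equivariantized by $G$, is weakly group-theoretical by the choice of $\B_1$. But $\B_1$ is an equivariantization of a group extension of that category \cite[Section 4.4]{DGNO10}, which contradicts Lemma \ref{lem:known}(1). So $\B_1$ has no non-trivial Tannakian subcategory. In particular it is reduced.

An Ising category has a non-transparent invertible object. Hence Lemma \ref{lem:known}(2) shows that the proper fusion subcategories of $\B_1$ are pointed, so they lie in $\B_1'$.
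\end{proof}

\begin{proposition}\label{prop:simple}
In an almost simple unitary category, every non-transparent simple object $X$ is universal.
\end{proposition}

\begin{proof}
Every non-transparent simple object $Y$ generates $\B$, so it is not invertible. By \eqref{eqn:notransparent}, each non-trivial simple summand of $Y\ot Y^\ast$ generates $\B$ too. In particular $X$ satisfies \eqref{P}. If $c_{Y,I}c_{I,Y}$ is scalar, then $I$ centralizes $Y\ot Y^\ast$. Therefore
\begin{equation}\label{eqn:projective}
c_{Y,I}c_{I,Y}\text{ is non-scalar for all non-transparent simple }I,Y .
\end{equation}
By Theorem \ref{thm:main}, it remains to find an infinite image. When $d^2\notin\mathbb{Z}$, this follows from \cite{LR26}. The argument below covers all cases. Suppose that all images are finite. By cabling, all groups $G(w)$ are then finite.

\textit{Step 1.} Let $Y_1,\dots,Y_k$ be non-transparent simple objects. We claim that for some word $w$ there is a pure braid $\alpha$ on $Y_1\ot\cdots\ot Y_k\ot w$ which acts as a non-scalar operator, and which becomes trivial when any one of the $Y_i$ is erased.

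For $k=0$ take $c_{X,X}^2$. Given such an $\alpha$, add a strand $Y_{k+1}$ and take $\beta$ from Corollary \ref{cor:cross}. By \eqref{eqn:notransparent} and \eqref{eqn:projective}, the commutator $\beta\alpha\beta^{-1}\alpha^{-1}$ is non-scalar. It becomes trivial when any one of $Y_1,\dots,Y_{k+1}$ is erased. This proves the claim.

\textit{Step 2.} In $\End(T^{\ot k}\ot Z^m)$ put $Q_i=(1-e_i)^{\ot k}\ot1$ for $i=1,2$. A colored braid carries $Q_i$ to the projection $(1-e)^{\ot k}\ot1$ on a word $Z^k\ot w$. Let $N_i\subset G(T^{\ot k}\ot Z^m)$ be the subgroup which corresponds to $G_1\cap\cdots\cap G_k\subset G(Z,\dots,Z,w)$. Put
$$\widehat Q_i=1-|N_i|^{-1}\sum_{g\in N_i}g .$$
For $g\in N_i$ we have $g-1=Q_i(g-1)Q_i$, so $\widehat Q_i\leq Q_i$. By Step 1 and Lemma \ref{lem:kernel}, $\tau(Q_i-\widehat Q_i)\to0$ as $m\to\infty$.

Write $\rk(x)$ for the trace of the support of $x$. By \eqref{eqn:TL}, the operator $(1-e_1)(1-e_2)(1-e_1)$ has eigenvalues $1,t,0$, with spectral projections of traces $1-2t,\,t,\,t$. So the non-zero eigenvalues of $Q_1Q_2Q_1$ are
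\begin{equation}\label{eqn:binomial}
t^j,\quad\text{with weights}\quad\binom kjt^j(1-2t)^{k-j}\qquad(0\leq j\leq k).
\end{equation}
In particular $\rk(Q_1Q_2)=(1-t)^k$. Choose $m$ so large that $\rk(\widehat Q_1\widehat Q_2)\geq\frac12(1-t)^k$.

If $s\leq\widehat Q_i$ is a projection, the average of $\tau((1-g)s)$ over $g\in N_i$ is $\tau(s)$. Also $|\tau((1-g)s)|\leq2\rk((1-g)s)$. So some $g\in N_i$ satisfies $\rk((g-1)s)\geq\tau(s)/2$. Apply this first to the range of $\widehat Q_1\widehat Q_2$, obtaining $g_1\in N_1$. Then apply it to the range of $\widehat Q_2(g_1-1)^\ast$, and take adjoints. We find $g_2\in N_2$ such that
\begin{equation}\label{eqn:rank}
x=(g_1-1)(g_2-1)\quad\text{has}\quad\rk(x)\geq\tfrac18(1-t)^k .
\end{equation}

\textit{Step 3.} Let $\B$ be defined over a number field of degree $N$. The element $x^\ast x$ lies in the integral group ring of a finite group. Its eigenvalues are therefore algebraic integers, and all their Galois conjugates lie in $[0,16]$. Suppose that it has $n$ non-zero eigenvalues on a space $\Hom(S,T^{\ot k}\ot Z^m)$. Their product is a non-zero algebraic integer in the number field, so it is at least $16^{-(N-1)n}$. Consequently at least half of them exceed $\delta=16^{-2N}$. Summing over $S$, the spectral projection of $x^\ast x$ for $(\delta,\infty)$ has trace at least $\rk(x)/2$.

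Now $x=(g_1-1)Q_1Q_2(g_2-1)$ and $\|g_i-1\|\leq2$. By the minimax principle and \eqref{eqn:rank}, the spectral projection of $Q_1Q_2Q_1$ for $(\delta/16,\infty)$ has trace at least $(1-t)^k/16$. But $\delta$ does not depend on $k$, so only boundedly many $j$ in \eqref{eqn:binomial} contribute to it. Their total weight is $o((1-t)^k)$. For large $k$ this is a contradiction.
\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{thm:dichotomy}
Let $\B$ be generated by a non-zero object $X$. If $\B$ is weakly group-theoretical, then $B_n$ has finite image in $\End(X^{\ot n})$ for all $n$. Otherwise statement {\rm(2)} of Theorem \ref{thm:1.2} holds.
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{lem:known}(3). For the second, take $\B_1$ from Lemma \ref{lem:reduction}, a non-transparent simple $X_1\in\B_1$, and the corresponding $Y\in\B$. By Proposition \ref{prop:simple}, $X_1$ is universal, say with $\iota:\1\to X_1^{\ot m}$.

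For each $l$, choose a simple $S_1$ such that $W_1=\Hom(S_1,X_1^{\ot l})$ has dimension at least $d(X_1)^l/C$. Every unitary operator on the subspace $W_1\ot\iota$ is a limit of braids in $B_{l+m}$.

Choose $k$ with $Y\subset X^{\ot k}$, and let $n\geq k(l+m)$. Cabling and adding strands gives a homomorphism $B_{l+m}\to B_n$. By Lemma \ref{lem:reduction}, the $B_{l+m}$-module $\Hom(S_1,X_1^{\ot(l+m)})$ embeds in a sum of modules $\Hom(S,X^{\ot n})$. So the closure of the image of $B_n$ has a closed subgroup which acts on a copy of $W_1$ in this sum through the full unitary group. That representation is irreducible, so it embeds isometrically in a single $\Hom(S,X^{\ot n})$. Now take $l=\lfloor n/k\rfloor-m$ and any $\lambda$ with $1<\lambda<d(X_1)^{1/k}$.
\end{proof}

This proves Theorem \ref{thm:1.2}. It also gives the equivalence of (2) and (3) in Theorem \ref{thm:1.1}.

\subsection{The case of quantum doubles}

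Recall that a finite-dimensional Kac algebra is a finite-dimensional $C^\ast$-Hopf algebra. Its representation category is unitary.

\begin{corollary}\label{cor:double}
Let $\C$ be a fusion category which is Morita equivalent to a unitary one, and let $X$ generate $\Z(\C)$. Then either $\C$ is weakly group-theoretical and all braid group images of $X$ are finite, or $X$ satisfies statement {\rm(2)} of Theorem \ref{thm:1.2}. This applies in particular to the representation categories of:
\begin{itemize}
\item[\rm(1)] Every left partial dual of a Kac algebra $H$. The same alternative holds for it as for $H$;
\item[\rm(2)] Every generalized double $K^{\ast\mathrm{cop}}\bowtie_\sigma H$ of Kac algebras. For any Hopf pairing $\sigma$, the first alternative holds if and only if it holds for both $H$ and $K$.
\end{itemize}
\end{corollary}

\begin{proof}
The center is a Morita invariant, and the center of a unitary fusion category is unitary \cite{Mug03,Gal14}. By Lemma \ref{lem:known}(1), $\C$ is weakly group-theoretical if and only if $\Z(\C)$ is. So Theorem \ref{thm:dichotomy} applies. A left partial dual of $H$ is Morita equivalent to $H$ by \cite{Li23}, which gives (1). By \cite[Theorem 1.1]{HKL25}, $K^{\ast\mathrm{cop}}\bowtie_\sigma H$ is a left partial dual of $K^{\mathrm{op}}\ot H$. This gives (2), again by Lemma \ref{lem:known}(1).
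\end{proof}

The second alternative holds for every unitary fusion category of non-integer dimension, for example for the even parts of the Haagerup and extended Haagerup subfactors. For Hopf algebras the following remains open.

\begin{question}\label{question}
Does the second alternative of Corollary \ref{cor:double} hold for some Kac algebra?
\end{question}

This is the case of Kac algebras in the question of \cite{ENO11} whether every fusion category of integer dimension is weakly group-theoretical. By Corollary \ref{cor:double}, a negative answer would follow if the closure of the group generated by the braiding on $D(H)^{\ot n}$ always had dimension $e^{o(n)}$.

\end{document}
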